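\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\tors}{\mathrm{tors}}\newcommand{\qc}{\mathrm{qc}}
\newcommand{\ov}{\overline}
\newcommand{\isomto}{\overset{\sim}{\longrightarrow}}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
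\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}\DeclareMathOperator{\Fib}{Fib}\DeclareMathOperator{\Coker}{Coker}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}
\begin{document}

\title{Purity for Azumaya algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F22; Secondary 14A20, 14F08, 16H05.}
\keywords{Azumaya algebra, Brauer group, purity, resolution property, twisted sheaf.}

\begin{abstract}
By the purity theorem of Gabber and \v{C}esnavi\v{c}ius, classes in $H^2(-,\bG_m)$ extend across a closed subset of codimension $\ge 2$ that lies in the regular locus. We ask whether the extension of the class of an Azumaya algebra is again the class of an Azumaya algebra. We prove that it is on every Noetherian, separated algebraic space with the resolution property, and we construct a scheme of finite type over $\bC$ on which it is not. For the positive result, we show that $\Br(X)=H^2(X,\bG_m)_\tors$ for every quasi-compact, separated algebraic space $X$ with the resolution property. In particular, $X$ need not have any nontrivial line bundles.
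\end{abstract}

\maketitle
\tableofcontents

\section{The purity question for Azumaya algebras}

The purity theorem for the Brauer group, whose proof was completed by \v{C}esnavi\v{c}ius \cite[Thm.~1.1]{Ces19} after several works of Gabber, gives
\[
H^2(X,\bG_m)\isomto H^2(X-Z,\bG_m)
\]
whenever $X$ is a Noetherian scheme whose local rings along the closed subset $Z$ are regular of dimension $\ge 2$. For torsion classes, \v{C}esnavi\v{c}ius and Scholze \cite[Thm.~1.1.4]{CS24} also allow complete intersections of dimension $\ge 4$. These are statements about cohomology, whereas the question of Auslander and Goldman \cite{AG60} from which they arose is about the subgroup $\Br(X)\subset H^2(X,\bG_m)_\tors$ of classes of Azumaya algebras. We prove purity for this subgroup when $X$ is separated and has the \emph{resolution property}, that is, when every quasi-coherent $\cO_X$-module is a quotient of a direct sum of vector bundles.

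\begin{thm}[\S\ref{purity-pf}]\label{purity}
Let $X$ be a Noetherian, separated algebraic space with the resolution property, and let $Z\subset X$ be a closed subset at each point of which the strict local ring of $X$ is either regular of dimension $\ge 2$ or a complete intersection of dimension $\ge 4$. Then
\[
\Br(X)\isomto \Br(X-Z)\isomto H^2(X-Z,\bG_m)_\tors.
\]
\end{thm}

For regular $X$, this answers the question of Auslander--Goldman in its global form.

\begin{thm}[\S\ref{AG-pf}]\label{AG}
Let $X$ be a Noetherian, integral, regular, separated algebraic space with the resolution property \textup{(}the latter is automatic for schemes\textup{)}, and let $K$ be its function field. Then
\[
\textstyle \Br(X)=\bigcap_{x\in X\text{ of height }1}\Br(\cO_{X,x})\qquad\text{in}\qquad \Br(K).
\]
\end{thm}

One cannot expect to extend a given algebra rather than its class, even over smooth affine varieties \cite{AW14}. Granted cohomological purity, both theorems follow from our key result.

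\begin{thm}[\S\ref{key-pf}]\label{key}
For a quasi-compact, separated algebraic space $X$ with the resolution property,
\[
\Br(X)=H^2(X,\bG_m)_\tors.
\]
\end{thm}

The question of when this equality holds goes back to Grothendieck \cite[\S2]{Gro68}. The main cases in the literature are the following (see also \cite[Rem.~2.4]{GHM26}).
\begin{enumerate}[label=\textup{(\roman*)}]
\item Regular Noetherian schemes of dimension $\le 2$ are treated in \cite[\S2]{Gro68}.
\item\label{affine} Affine schemes, and separated unions of two affines, are treated by Gabber in \cite[II, Thm.~1]{Gab81}.
\item Schemes with an ample line bundle are treated by Gabber and by de Jong \cite{dJ}.
\item Separated surfaces, and contractions of finitely many curves in quasi-projective varieties, are treated by Schr\"oer \cite{Sch01} and Mathur \cite{Mat22}.
\item Torsors under abelian schemes over a base with an ample line bundle are treated by Gallardo, Hernandez, and Mathur \cite[Thm.~1.5]{GHM26}.
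\end{enumerate}
Of these, we use only the affine case of \ref{affine}.

The resolution property holds for schemes with an ample family of line bundles, so for regular, Noetherian, separated schemes \cite[II, \S2.2]{SGA6}, but it reaches well beyond them. It holds for the quotient of a quasi-affine variety by a free and proper action of an affine algebraic group \cite[\S2]{Tho87}, and such a quotient need not be a scheme even when it is smooth. It also holds for proper surfaces \cite{Gro12}, some of which have trivial Picard group \cite{Sch99}, and for everything that is quasi-projective over a product of such surfaces.

To prove Theorem \ref{key}, we must construct a twisted vector bundle for a given torsion class. As in \cite{dJ}, we start with twisted objects that have singularities and cancel these by passing to the kernel of a map. There the map is supplied by ampleness and a Bertini theorem. We have neither, and proceed in three steps, all of which use an affine torsor $W\to X$ in the style of Jouanolou \cite{Jou73}.

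Firstly, in \S\ref{subquot} we find a single vector bundle $V$ such that the other bundles we need are subquotients of $V^{\oplus h}$, with a polynomial bound on $h$. This uses separatedness and a version of Beilinson's resolution of the diagonal \cite{Bei78}. Secondly, in \S\ref{almost} we push a twisted vector bundle down from $W$ and obtain twisted perfect complexes on $X$ that locally are free up to a summand of arbitrarily small relative size. Thirdly, in \S\ref{shorter} we cancel the singular part of one such complex against the free part of another. Each cancellation creates new singularities, so this sets off an infinite chain of corrections. However, the multiplicities along the chain decay exponentially, so the polynomial bound of the first step lets us close the chain into a loop. The outcome is an almost free complex that is shorter by one, and we iterate.

It is natural to hope that Theorem \ref{purity}, like its cohomological counterpart, holds with no assumption on $X$ away from $Z$. This is false.

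\begin{thm}[Appendix \ref{app}]\label{counter}
There are a scheme $X$ of finite type over $\bC$, a closed subset $Z\subset X$ of codimension $3$ that lies in the smooth locus, and an Azumaya algebra of degree $2$ on $X-Z$ whose class is not in the image of $\Br(X)\to\Br(X-Z)$.
\end{thm}

The example of a scheme with $\Br\ne H^2(-,\bG_m)_\tors$ in \cite[Cor.~3.11]{EHKV01} is obstructed at singular points, whereas here the obstruction disappears once we remove smooth points. Our $X$ is not separated. We do not decide whether either of the two global assumptions of Theorem \ref{purity} may be dropped while keeping the other.

\subsection{Notation and conventions}\label{conv}
Cohomology is \'etale, vector bundles have finite rank, and subbundles are locally direct summands. Tensor products and pullbacks of complexes are derived. A complex is \emph{connective} if its cohomology sheaves vanish in positive degrees. Geometric points have algebraically closed residue fields. A perfect complex $F$ has \emph{amplitude $[-a,0]$} if each geometric fiber $F(x)$ has cohomology only in these degrees; for $a=0$ this means that $F$ is a vector bundle.

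Given $\alpha\in H^2(X,\bG_m)$, we fix a $\bG_m$-gerbe of class $\alpha$. A \emph{$j$-twisted} sheaf or complex on an $X$-space is a quasi-coherent one of weight $j$ on the base change of the gerbe; \emph{twisted} means $1$-twisted. Weights add under tensor products, objects of weight $0$ are ordinary ones, and \'etale locally on $X$ all twists may be trivialized. The class $\alpha$ lies in $\Br(X)$ if and only if there is a twisted vector bundle of everywhere positive rank (see \cite{dJ} or \cite[\S3.1]{Lie08}).

\section{Passage to an affine torsor}

The resolution property enters only through the following form of Jouanolou's trick. After proving it, we fix the setting for \S\S\ref{subquot}--\ref{shorter}.

\subsection{Torsors under vector bundles}\label{torsors}
A torsor $\pi\colon W\to X$ under a vector bundle of rank $e$ is the space of retractions of a subbundle $s\colon\cO_X\hookrightarrow A_1$, where $A_1$ is a vector bundle of rank $e+1$. It is the complement of the hyperplane $\{s=0\}$ in $\ov W:=\Proj(\Sym A_1)$. We have
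\[
\textstyle\cA:=\pi_*\cO_W=\varinjlim_m A_m,\qquad\text{where}\quad A_m:=\Sym^m A_1
\]
and the transition maps, given by multiplication by $s$, are inclusions of subbundles. At a geometric point $x$, the fiber $A_m(x)$ is the space of polynomials of degree $\le m$ on the affine space $W_x$.

\begin{lemma}\label{jou}
A quasi-compact, separated algebraic space $X$ with the resolution property admits a torsor $W\to X$ under a vector bundle such that $W$ is an affine scheme.
\end{lemma}

\begin{proof}
Let $\varpi\colon W_\infty\to X$ be the fiber product of a set of representatives of all such torsors. For a quasi-coherent $\cF$, a class in $H^1(X,\cF)$ is an extension $0\to\cF\to\cG\to\cO_X\to0$. Some vector bundle maps to $\cG$ and surjects onto $\cO_X$, and the extension splits over the torsor of sections of this surjection. Thus $H^1(X,\cF)\to H^1(W_\infty,\varpi^*\cF)$ vanishes. If $\cF=\varpi_*\cF'$ with $\cF'$ quasi-coherent, then this map is split injective and its source is $H^1(W_\infty,\cF')$, because $\varpi$ is affine. By Serre's criterion \cite[07V6]{SP}, $W_\infty$ is affine. By \cite[Thm.~C]{Ryd15}, so is some finite subproduct, and the latter is a torsor under a vector bundle.
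\end{proof}

\subsection{The setting}\label{setting}
Until \S\ref{key-pf}, we let $X$ be a nonempty, connected, separated algebraic space of finite type over $\bZ$. We fix a torsor $\pi\colon W\to X$ as in \S\ref{torsors} with $W$ affine and $e\ge1$, and a class $\alpha\in H^2(X,\bG_m)$ killed by an integer $n>0$. By Gabber's theorem \cite[II, Thm.~1]{Gab81}, every affine $X$-scheme has a twisted vector bundle of constant positive rank. We fix one on $W$, call it $E_1$, and set $E_{-1}:=E_1^\vee$.

\begin{lemma}\label{surj}
There is an integer $c\ge1$ with the following properties for $j=\pm1$, every $j$-twisted coherent sheaf $\cM$ on $W$, and every $k\ge0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If every strict stalk of $\cM$ has a free quotient of rank $k$, then there is a surjection $\cM^{\oplus c}\to E_j^{\oplus k}$.
\item If every geometric fiber of $\cM$ has dimension $\le k$, then there is a surjection $E_j^{\oplus ck}\to\cM$.
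\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=\Spec R$ and $d=\dim R$. Let $M$ and $M'$ be finite $R$-modules such that $M'_{\mathfrak m}$ is a quotient of $M_{\mathfrak m}$ for each maximal ideal $\mathfrak m$. By the Chinese remainder theorem, for any finite set of closed points some map $M\to M'$ is surjective at all of them. Given a map $M^{\oplus i}\to M'$, we apply this to a set that meets each irreducible component of the support of the cokernel. We get a map $M^{\oplus (i+1)}\to M'$ whose cokernel has support of smaller dimension. Hence $M'$ is a quotient of $M^{\oplus(d+1)}$.

Now let $M$ be the $R$-module $\cM\otimes E_j^\vee$. The largest rank of a free quotient of $M_{\mathfrak m}$ is the rank of the pairing $\Hom(M_{\mathfrak m},R_{\mathfrak m})\times M_{\mathfrak m}\to R/\mathfrak m$, so it does not change under strict Henselization. In (a) we thus get a surjection $M^{\oplus(d+1)}\to R^{\oplus k}$, and in (b) a surjection $R^{\oplus(d+1)k\rk E_j}\to M$. We tensor these with $E_j$. It remains to note that $M\otimes E_j=\cM\otimes\mathcal{E}nd(E_j)$ surjects onto $\cM$ and is a quotient of $\cM^{\oplus c_0}$, where $c_0$ is the number of generators of $\mathcal{E}nd(E_j)$.
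\end{proof}

\section{Subquotients of the multiples of one vector bundle}\label{subquot}

On a projective variety, every vector bundle is a subbundle of a globally generated one. Proposition \ref{SL} is a quantitative substitute for this on $X$. The bound in it comes from the following estimate, which over a field is standard.

For a proper algebraic space $Y$ over $\bZ$ and a complex $C\in D^b_{\mathrm{coh}}(Y)$, let $h(C)$ be the sum over $i$ of the minimal numbers of generators of the groups $H^i(Y,C)$. Since $\bZ$ is a principal ideal domain, the value of $h$ at one vertex of an exact triangle is at most the sum of its values at the other two.

\begin{lemma}\label{growth}
For such $Y$ and $C$ and a vector bundle $A$ on $Y$, the function
\[
m\mapsto h(C\otimes\Sym^mA\otimes(\Sym^mA)^\vee)
\]
is bounded by a polynomial.
\end{lemma}

\begin{proof}
We may assume that $A$ has constant rank $r$. Pullback to the flag bundle of $A$ preserves cohomology, so we may assume that $A$ is filtered with line bundles $L_1,\dots,L_r$ as quotients. Then $\Sym^mA\otimes(\Sym^mA)^\vee$ is filtered by polynomially many line bundles $L^\lambda=\bigotimes L_i^{\lambda_i}$ with $|\lambda|:=\sum|\lambda_i|\le2m$. It suffices to bound $h(\cF\otimes L^\lambda)$ by a polynomial in $|\lambda|$ for every coherent $\cF$.

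We use Noetherian induction on the support of $\cF$, which we may take to be $Y$. Over a dense open there are isomorphisms $\cF\simeq\cF\otimes L_i$. Extend their graphs to coherent subsheaves $\cF_i\subset\cF\oplus(\cF\otimes L_i)$. The kernels and cokernels of the two projections from $\cF_i$ have smaller support. By induction,
\[
|h(\cF\otimes L^\lambda\otimes L_i)-h(\cF\otimes L^\lambda)|
\]
is bounded by a polynomial in $|\lambda|$. We conclude by summing along a shortest path from $0$ to $\lambda$.
\end{proof}

\subsection{Kernels that produce complexes of vector bundles}\label{kernels}
By \cite{CLO12}, $X$ is open in a proper algebraic space over $\bZ$. Extend $A_1$ to a coherent sheaf on the latter, and let $Y$ be the Grassmannian of locally free quotients of rank $e+1$ of this sheaf. Then $Y$ is proper over $\bZ$, contains $X$ as an open subspace, and carries a vector bundle $\ov A$ that extends $A_1$.

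Let $Y\times X$ be the derived product over $\bZ$, with projections $p_1$ and $p_2$. It is the usual product if $X$ is $\bZ$-flat, and in general its structure sheaf has coherent cohomology in degrees $-1$ and $0$. Since $Y$ is separated, the graph $\gamma\colon X\to Y\times X$ is a closed immersion, so $\cO_\Gamma:=\gamma_*\cO_X$ is coherent.

We work with $\bZ$-linear stable $\infty$-categories. Let $\cK$ be that of bounded complexes of vector bundles on $X$ up to chain homotopy; we do \emph{not} invert quasi-isomorphisms. Let $\cD\subset\Perf(Y)\otimes_\bZ\cK$ be the stable subcategory generated by the objects $G\otimes V$ with $G\in\Perf(Y)$ and $V$ a vector bundle on $X$. There is an exact functor
\[
u\colon\cD\to\Perf(Y\times X),\qquad G\otimes V\mapsto G\boxtimes V.
\]
By the K\"unneth formula, its effect on the mapping complexes between generators is the map
\begin{equation}\label{kunneth}
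\RHom_Y(G,G')\otimes_\bZ\Hom_X(V,V')\longrightarrow\RHom_Y(G,G')\otimes_\bZ\RHom_X(V,V').
\end{equation}
For a coherent $\cM$ on $Y$, the functor $R\Gamma(Y,-\otimes\cM)\colon\Perf(Y)\to\Perf(\bZ)$ induces an exact functor
\[
\Phi_\cM\colon\cD\to\cK,\qquad G\otimes V\mapsto R\Gamma(Y,G\otimes\cM)\otimes_\bZ V.
\]
By the K\"unneth formula again, the image of $\Phi_\cM(K)$ in $D_\qc(X)$ is $Rp_{2*}(u(K)\otimes p_1^*\cM)$.

\begin{lemma}\label{graph}
For each $i\ge0$ there are a $K_i\in\cD$ and a map $u(K_i)\to\cO_\Gamma$ whose cone has cohomology only in degrees $\le-i$.
\end{lemma}

\begin{proof}
We make two observations.

(1) \emph{For $K\in\cD$, every map $G\boxtimes V\to u(K)$ is in the image of $u$ after precomposition with $G\boxtimes(V\otimes A_m^\vee)\to G\boxtimes V$ for large $m$.} Indeed, $W$ is affine, so
\[
\textstyle\varinjlim_m\RHom_X(V\otimes A_m^\vee,V')=R\Gamma(W,\pi^*(V^\vee\otimes V'))
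\]
is concentrated in degree $0$. Thus \eqref{kunneth}, with $V\otimes A_m^\vee$ in place of $V$, is a quasi-isomorphism in the colimit over $m$. By exactness, the same holds with any $K\in\cD$ in place of $G'\otimes V'$.

(2) \emph{For a connective $C\in D_\qc(Y\times X)$ with $H^0(C)$ coherent, there are a connective $G\in\Perf(Y)$ and a map $G\boxtimes A_m^\vee\to C$ that is surjective on $H^0$.} Indeed, let $C_W$ be the pullback of $C$ to $Y\times W$. The projection $r\colon Y\times W\to Y$ is affine, so
\[
\textstyle r_*C_W=\varinjlim_m Rp_{1*}(C\otimes p_2^*A_m)
\]
is connective and its $H^0$ generates $H^0(C_W)$. Represent $r_*C_W$ by a complex of quasi-coherent sheaves in degrees $\le0$ \cite[08H1]{SP}. Some coherent subsheaf of its term of degree $0$ already generates $H^0(C_W)$. Approximating this subsheaf by a perfect complex \cite[08HP]{SP}, we get a connective perfect $G\to r_*C_W$ such that $r^*G\to C_W$ is surjective on $H^0$. By compactness, $G$ maps to a term of the colimit, which gives $G\boxtimes A_m^\vee\to C$. The map $r^*G\to C_W$ factors through the pullback of the latter, so (2) follows from the faithful flatness of $\pi$.

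Now set $K_0=0$. Given $K_i$, with cone $C_i$, use (2) to find a connective perfect $G$, a vector bundle $V$, and a map $G\boxtimes V[i]\to C_i$ that is surjective on $H^{-i}$. Replacing $V$ by $V\otimes A_m^\vee$ preserves this surjectivity. So, by (1), we may assume that the composite $G\boxtimes V[i]\to C_i\to u(K_i)[1]$ comes from a map $G\otimes V[i]\to K_i[1]$ in $\cD$. Let $K_{i+1}$ be the fiber of that map. By the octahedral axiom, there is a map $u(K_{i+1})\to\cO_\Gamma$ with the same cone as $G\boxtimes V[i]\to C_i$, and this cone lies in degrees $\le-i-1$.
\end{proof}

\begin{prop}\label{SL}
There are a nonzero vector bundle $V$ on $X$ and a polynomially bounded sequence of integers $h_m$ such that, for every $m\ge0$, the bundle $V\otimes A_m\otimes A_m^\vee$ is a subbundle of a vector bundle that is a quotient of $V^{\oplus h_m}$.
\end{prop}

\begin{proof}
The functor $Rp_{2*}$ has finite cohomological dimension on quasi-coherent complexes, and $Rp_{2*}(\cO_\Gamma\otimes p_1^*\cM)=\cM|_X$. So, if we take $K=K_i$ from Lemma \ref{graph} with $i$ large, then for every coherent $\cM$ on $Y$ there is a map $\Phi_\cM(K)\to\cM|_X$ in $D_\qc(X)$ whose cone lies in degrees $\le-2$. The object $K$ is an iterated extension of finitely many objects $G_l\otimes V_l$, and we set $V:=\cO_X\oplus\bigoplus_lV_l$.

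Each $R\Gamma(Y,G_l\otimes\cM)$ is quasi-isomorphic to a complex of free $\bZ$-modules of total rank at most $2h(G_l\otimes\cM)$. Cones in $\cK$ are mapping cones of chain maps. Hence $\Phi_\cM(K)$ is represented by a bounded complex $T^\bullet$ whose terms are direct summands of
\[
\textstyle V^{\oplus h_\cM},\qquad\text{where}\quad h_\cM:=2\sum_lh(G_l\otimes\cM).
\]
This complex is exact in positive degrees, so the image of $T^0\to T^1$ is a vector bundle. The quotient $B:=\Coker(T^{-1}\to T^0)$ of $V^{\oplus h_\cM}$ is an extension of this image by $H^0(T^\bullet)=\cM|_X$. Thus, if $\cM|_X$ is a vector bundle, then so is $B$, and $\cM|_X$ is a subbundle of it.

Extend $V$ to a coherent sheaf $\ov V$ on $Y$ and take $\cM=\ov V\otimes\Sym^m\ov A\otimes(\Sym^m\ov A)^\vee$. Lemma \ref{growth}, applied to the complexes $G_l\otimes\ov V$, bounds $h_\cM$ by a polynomial in $m$.
\end{proof}

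\begin{rem}
Separatedness is essential for this argument. On the affine line with a doubled origin, a vector bundle gives two lattices at the origin. The distance between them does not grow under passage to multiples or subquotients, yet it is unbounded already for line bundles.
\end{rem}

\section{Twisted complexes that are almost free}\label{almost}

In this section we produce the input for the induction of \S\ref{shorter}. We first extend a twisted vector bundle from $W$ to a connective perfect complex on $\ov W$. If $X$ is regular, then any coherent extension works. In general we adapt a $K$-theoretic argument of Gabber \cite[II]{Gab81} and the approximation argument of Lipman--Neeman \cite{LN07}.

\subsection{Three standard facts}\label{facts}
For a separated algebraic space $S$ of finite type over $X$, let $K^{(j)}(S)$ be the Grothendieck group of $j$-twisted perfect complexes. These groups form a graded ring. Since $n\alpha=0$, there is an $n$-twisted line bundle $\Lambda$ on $X$.
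\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{thomason} A twisted perfect complex on an open $U\subset S$ extends to one on $S$ if and only if its class comes from $K^{(1)}(S)$. Indeed, twisted complexes form a direct factor of $D_\qc$ of a $\mu_n$-gerbe. By \cite[Thm.~A]{HR17}, they are generated by perfect complexes, also with supports in $S-U$. So the theorems of Neeman \cite[Thm.~2.1]{Nee96} and Thomason \cite[Thm.~2.1]{Tho97} apply.
\item\label{nilp} If $S$ is quasi-affine, then the elements of rank $0$ in $K^{(0)}(S)$ are nilpotent \cite[VI, 6.9]{SGA6}. Hence every $x\in K^{(j)}(S)_\bQ$ of constant nonzero rank is a unit, as one sees from $x^n[\Lambda]^{-j}$.
\item\label{square} For an open $U\subsetneq S$, there are an open $U'\supsetneq U$ and an \'etale map $N\to U'$ from an affine scheme that is an isomorphism over $U'-U$. (Shrink an elementary \'etale neighborhood of a generic point of $S-U$.) Set $N_U:=N\times_{U'}U$. By descent, twisted complexes on $U$ and $N$ glue along an isomorphism over $N_U$. In particular, those on $U'$ that vanish on $U$ amount to those on $N$ that vanish on $N_U$.
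\end{enumerate}

\begin{lemma}\label{extend}
There is a twisted perfect complex on $\ov W$ whose restriction to $W$ is a vector bundle of positive rank.
\end{lemma}

\begin{proof}
We first construct a twisted perfect complex $Q$ of constant positive rank on $\ov W$ by Noetherian induction. Suppose that we have such a complex $Q_U$ on a possibly empty open $U\subsetneq\ov W$. Choose $N\to U'$ as in \S\ref{facts}\ref{square} and a twisted vector bundle $Q_N$ of constant positive rank on $N$. For $S\in\{U,N\}$, set
\[
x_S:=[Q_S]/\rk Q_S\in K^{(1)}(S)_\bQ\qquad\text{and}\qquad\nu_S:=x_S^n[\Lambda]^{-1}-1\in K^{(0)}(S)_\bQ.
\]
By \S\ref{facts}\ref{nilp}, for some $l\ge1$ both $\nu_S^l$ vanish on $N_U$. Let $g\in\bQ[t]$ be the truncation of $(1+t)^{-1/n}$ modulo $t^l$, and set $\xi_S:=x_Sg(\nu_S)$. On $N_U$ we have $\xi_U^n=[\Lambda]=\xi_N^n$. So $\eta:=\xi_U/\xi_N$ has rank $1$ and satisfies $\eta^n=1$. Since $1+\eta+\dots+\eta^{n-1}$ is a unit, $\eta=1$.

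For a sufficiently divisible $m>0$, we may thus represent $m\xi_U$ by a complex on $U$ whose class on $N_U$ comes from $K^{(1)}(N)$. By \S\ref{facts}\ref{thomason}, its restriction to $N_U$ extends to $N$. On the connected components of $N$ that miss $N_U$, we take the extension to be a multiple of $Q_N$ of rank $m$. Gluing gives a complex of rank $m$ on $U'$, which completes the induction.

By \S\ref{facts}\ref{nilp}, we have $[Q|_W]=[E_1]\cdot z$ for some $z\in K^{(0)}(W)_\bQ$ of positive rank. By Serre's splitting theorem, a positive multiple of $z$ is the class of a vector bundle $M$. For a suitable $k>0$, the class of $E_1\otimes M^{\oplus k}$ in $K^{(1)}(W)$ is then a multiple of $[Q|_W]$, so this bundle extends by \S\ref{facts}\ref{thomason}.
\end{proof}

\begin{lemma}\label{connective}
The complex in Lemma \ref{extend} may be chosen to be connective.
\end{lemma}

\begin{proof}
Let $Q$ be a twisted perfect complex on $\ov W$ that is connective on an open $U\subsetneq\ov W$, and choose $N\to U'$ as in \S\ref{facts}\ref{square}. By Noetherian induction, starting from $U=W$, it suffices to make $Q$ connective on $U'$ without changing it on $U$.

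The complex $C_0:=\tau^{>0}(Q|_{U'})$ is bounded, has coherent cohomology, and vanishes on $U$. We claim that for every $j$ there are a twisted perfect $C$ on $U'$ that vanishes on $U$ and a map $C\to C_0$ whose cone lies in degrees $\le-j$. For this we may work on $N$. Let $f_1,\dots,f_r$ cut out $N-N_U$, and let $E$ be a twisted vector bundle of positive rank on $N$. Start with $C=0$, and suppose that the current cone $C_1$ has top cohomology in degree $b$. Choose a map $E^{\oplus k}[-b]\to C_1$ that is surjective on $H^b$. Since $C_1$ vanishes on $N_U$, the Koszul description of local cohomology shows that this map factors through $E^{\oplus k}\otimes\mathrm{Kos}(f_1^m,\dots,f_r^m)[-b]$ for large $m$, where the Koszul complex lies in degrees $[-r,0]$. The cone $C_1'$ of the factored map lies in degrees $<b$, and $\Fib(C_0\to C_1')$ is perfect and vanishes on $N_U$. The claim follows by iterating.

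The space $U'$ has finite quasi-coherent cohomological dimension and $Q$ is perfect, so for large $j\ge 2$ the map $Q|_{U'}\to C_0$ lifts to $C$. The lift is an isomorphism on $H^i$ for $i>0$, and $H^0(C)=0$. Hence for large $l$ the perfect complex
\[
\Fib(Q|_{U'}\to C)\oplus C[2l]
\]
is connective. It agrees with $Q$ on $U$ and has the same class as $Q|_{U'}$, so it extends to $\ov W$ by \S\ref{facts}\ref{thomason}.
\end{proof}

\begin{defn}\label{defect}
Let $F$ be a perfect complex on $X$ of any weight, $x$ a geometric point, and $F_x$ the pullback of $F$ to the strict local ring $\cO_x$. Let $t_x(F):=\sum_i\dim H^i(F(x))$, and let $f_x(F)$ be the largest $f$ such that $\cO_x^{\oplus f}$, placed in degree $0$, is a direct summand of $F_x$. The \emph{defect} of $F$ is
\[
\textstyle\df F:=\max_x\,(t_x(F)-f_x(F)).
\]
\end{defn}

The defect is subadditive in direct sums. Splitting off the free summand, we see that
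\begin{equation}\label{bounds}
f_x(F)\ge\rk F-\df F,\qquad t_x(F)\le\rk F+2\df F,\qquad \dim H^i(F(x))\le\df F\ \text{ for }i\ne0.
\end{equation}
Moreover, by considering an invertible minor, we see that
\begin{equation}\label{minor}
f_x(F)\ge f\quad\text{if some composite }\cO_x^{\oplus k}\to F_x\to\cO_x^{\oplus k'}\text{ has rank}\ge f\text{ at }x.
\end{equation}
For $a\ge0$, we consider the following statement.
\begin{itemize}
\item[$(\mathrm H_a)$] For $j=\pm1$ and every $\varepsilon>0$, there is a $j$-twisted perfect complex $F$ on $X$ of amplitude $[-a,0]$ with $\rk F>0$ and $\df F\le\varepsilon\rk F$.
\end{itemize}

\begin{prop}\label{start}
The statement $(\mathrm H_a)$ holds for some $a\ge0$.
\end{prop}

\begin{proof}
By the symmetry between $\alpha$ and $-\alpha$, it suffices to treat $j=1$. Let $Q$ be given by Lemma \ref{connective}, say of amplitude $[-a,0]$. Let $g\colon\ov W\to X$ be the projection, and set
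\[
F_m:=Rg_*(Q(m)).
\]
This complex is perfect and its formation commutes with base change, so its fibers lie in degrees $\ge-a$. For large $m$ it is connective by Serre vanishing, so it has amplitude $[-a,0]$. Its rank is a Hilbert polynomial with leading term $(\rk Q)\,m^e/e!$. It remains to show that $\df F_m=O(m^{e-1})$.

For this we may replace $X$ by an affine \'etale cover that trivializes $\alpha$. The restriction of $Q$ to the hyperplane $H=\{s=0\}$ is then a direct summand of an iterated extension of finitely many shifts of sheaves $\cO_H(i)$. Since $H$ is a projective bundle of relative dimension $e-1$, the cone $Rg_*(Q(m)|_H)$ of $s\colon F_{m-1}\to F_m$ has $t_x=O(m^{e-1})$, uniformly in $x$.

The vector bundle $Q|_W$ is a direct summand of some $\cO_W^{\oplus k}$. Clearing denominators, we get a $b>0$ and maps $Q(-b)\to\cO_{\ov W}^{\oplus k}\to Q(b)$ whose composite is $s^{2b}$. For $m\ge b$, they give a factorization
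\[
s^{4b}\colon F_{m-2b}\to A_{m-b}^{\oplus k}\to F_m\to A_{m+b}^{\oplus k}\to F_{m+2b}.
\]
By the previous paragraph, on the total cohomology of the fibers at $x$ this composite has rank at least $t_x(F_m)-O(m^{e-1})$. Then so does the map $A_{m-b}^{\oplus k}(x)\to A_{m+b}^{\oplus k}(x)$, and \eqref{minor} gives $f_x(F_m)\ge t_x(F_m)-O(m^{e-1})$.
\end{proof}

\section{Passage to a shorter complex}\label{shorter}

We now show that $(\mathrm H_a)$ implies $(\mathrm H_{a-1})$, which will finish the proof of Theorem \ref{key}. The shorter complex will be the fiber of the sum of two maps, one that removes the bottom degree and one that prevents a new top degree from appearing.

\subsection{Two types of maps}\label{types}
Fix integers $a,q\ge1$, and let $c$ be as in Lemma \ref{surj}. Let $F$ and $G$ be perfect complexes on $X$ of weights $j=\pm1$ and $-j$, respectively, both of amplitude $[-a,0]$ and of the same rank $\rho>0$. Assume that
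\[
\delta:=\max(\df F,\df G)\le\rho/(cq+1).
\]
Then $T:=G^\vee[a]$ has weight $j$ and amplitude $[-a,0]$. We say that a map between complexes of amplitude $[-a,0]$ is
\begin{itemize}
\item \emph{of type} I if on every geometric fiber it is injective on $H^{-a}$ and zero on $H^0$;
\item \emph{of type} S if on every geometric fiber it is surjective on $H^0$ and zero on $H^{-a}$.
\end{itemize}
For untwisted vector bundles $M$ and $B$ on $X$, we write $M\prec B$ (resp., $M\succ B$) if there is a map $F\otimes M\to T\otimes B$ of type I (resp., of type S). Both relations are compatible with direct sums and with tensoring by a vector bundle. If $M\prec B$ and $B$ is a subbundle of $B'$, then $M\prec B'$. If $M\succ B$ and $B'$ is a quotient bundle of $B$, then $M\succ B'$.

\begin{lemma}\label{maps}
In the setting of \S\ref{types}, there is an $N\ge1$ such that for every $m\ge0$,
\[
A_m^{\oplus q}\prec A_{m+N}^{\oplus c}\qquad\text{and}\qquad(A_{m+N}^\vee)^{\oplus c}\succ(A_m^\vee)^{\oplus q}.
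\]
\end{lemma}

\begin{proof}
By \eqref{bounds}, the spaces $H^0(T(x))=H^{-a}(G(x))^\vee$ have dimension $\le\delta$, and $f_x(F)\ge\rho-\delta\ge cq\delta$. Lemma \ref{surj} then supplies surjections
\[
H^0(\pi^*F)^{\oplus c}\to E_j^{\oplus cq\delta}\to H^0(\pi^*T)^{\oplus q}.
\]
Since $F$ and $T$ are connective and $W$ is affine, these come from maps
\[
\psi\colon\pi^*F^{\oplus c}\to E_j^{\oplus cq\delta}\to\pi^*T^{\oplus q}.
\]
The composite $\psi$ is of type S because it factors through a vector bundle and $a\ne0$. We repeat this with $F$ and $G$ interchanged, dualize, and shift by $a$. The result is a map of type I,
\[
\varphi\colon\pi^*F^{\oplus q}\to E_j^{\oplus cq\delta}[a]\to\pi^*T^{\oplus c}.
\]
Quasi-coherent cohomology on $X$ commutes with filtered colimits and $\cA=\varinjlim A_m$, so for some $N\ge 1$ the adjoints of $\varphi$ and $\psi$ factor through maps
\[
\varphi'\colon F^{\oplus q}\to T^{\oplus c}\otimes A_N\qquad\text{and}\qquad\psi'\colon F^{\oplus c}\to T^{\oplus q}\otimes A_N.
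\]
We compose these with the multiplication $A_N\otimes A_m\to A_{m+N}$ and with its transpose $A_N\otimes A_{m+N}^\vee\to A_m^\vee$, respectively, to get
\[
\varphi_m\colon F^{\oplus q}\otimes A_m\to T^{\oplus c}\otimes A_{m+N}\qquad\text{and}\qquad\psi_m\colon F^{\oplus c}\otimes A_{m+N}^\vee\to T^{\oplus q}\otimes A_m^\vee.
\]

Fix a geometric point $x$ of $X$. On $H^i$ of the fibers, $\varphi'$ is a matrix of polynomials on $W_x$ whose value at a closed point $w$ is $H^i(\varphi(w))$, and $\varphi_m$ is multiplication by this matrix on vectors of polynomials of degree $\le m$. For $i=0$ the matrix vanishes. For $i=-a$ its values are injective, so multiplication by it is injective because $W_x$ is integral. Thus $\varphi_m$ is of type I. Likewise, on $H^i$ of the fibers, the transpose of $\psi_m$ is multiplication by the transpose of the polynomial matrix of $\psi'$. This is zero for $i=-a$ and injective for $i=0$, so $\psi_m$ is of type S.
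\end{proof}

The next lemma closes the loop mentioned in the introduction.

\begin{lemma}\label{loop}
In the setting of \S\ref{types}, if $q\ge2c$, then there are vector bundles $M\ne0$ and $B$ on $X$ with
\[
M\prec B,\qquad M\succ B,\qquad\text{and}\qquad\rk B\le\tfrac{2c}{q}\rk M.
\]
\end{lemma}

\begin{proof}
Take $N$ from Lemma \ref{maps} and $V$, $h_m$ from Proposition \ref{SL}, and set $Q_{i,k}:=V\otimes A_{iN}\otimes A_{kN}^\vee$. By Lemma \ref{maps}, for all $i\ge0$,
\begin{equation}\label{steps}
Q_{i,i+1}^{\oplus q}\prec Q_{i+1,i+1}^{\oplus c}\qquad\text{and}\qquad Q_{i,i+1}^{\oplus c}\succ Q_{i,i}^{\oplus q}.
\end{equation}
Since $h_m$ is polynomially bounded, there is a $J\ge1$ with $h_{(J+1)N}\le2^J$. So $Q_{J+1,J+1}$ is a subbundle of a quotient bundle $B_*$ of $V^{\oplus2^J}$. Set
\[
M:=\bigoplus_{i=0}^JM_i\qquad\text{and}\qquad B:=\bigoplus_{i=0}^JB_i,
\]
where
\[
M_i:=Q_{i,i+1}^{\oplus2^{J-i}cq},\qquad B_0:=B_*^{\oplus c^2},\qquad B_i:=Q_{i,i}^{\oplus2^{J-i+1}c^2}\ \text{ for }1\le i\le J.
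\]
The first relation in \eqref{steps} gives $M_i\prec Q_{i+1,i+1}^{\oplus2^{J-i}c^2}$. For $i<J$ the right side is $B_{i+1}$, and for $i=J$ it is a subbundle of $B_0$. Hence $M\prec B$.

The second relation gives $M_i\succ Q_{i,i}^{\oplus2^{J-i}q^2}$. Since $Q_{0,0}=V$, every $B_i$, including $B_0$, is a quotient of $Q_{i,i}^{\oplus2^{J-i+1}c^2}$. As $q^2\ge2c^2$, we get $M_i\succ B_i$ for all $i$, so $M\succ B$. Finally,
\[
\rk B_i\le2^{J-i+1}c^2\rk Q_{i,i}\le2^{J-i+1}c^2\rk Q_{i,i+1}=\tfrac{2c}{q}\rk M_i.\qedhere
\]
\end{proof}

\begin{prop}\label{step}
For $a\ge1$, the statement $(\mathrm H_a)$ implies $(\mathrm H_{a-1})$.
\end{prop}

\begin{proof}
Fix $j=\pm1$ and an integer $q>2c$. By $(\mathrm H_a)$, there are $F$ and $G$ as in \S\ref{types}: we equalize their ranks by passing to multiples, which does not increase the ratios $\df/\rk$. Take $M$ and $B$ from Lemma \ref{loop}, let $\theta$ be the sum of a map of type I and a map of type S from $F\otimes M$ to $T\otimes B$, and set
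\[
F':=\Fib(\theta\colon F\otimes M\to T\otimes B).
\]
On every geometric fiber, $\theta$ is injective on $H^{-a}$ and surjective on $H^0$. By the long exact sequence, the $j$-twisted perfect complex $F'$ has amplitude $[-a+1,0]$.

It remains to estimate its defect. By \eqref{bounds}, we have $t_x(T\otimes B)=t_x(G)\rk B\le3\rho\rk B$, so
\[
t_x(F')\le t_x(F)\rk M+3\rho\rk B.
\]
The complex $(F\otimes M)_x$ has a free summand $P$ of rank $f_x(F)\rk M$. By the long exact sequence, the image of $H^0(F'(x))$ under $F'_x\to(F\otimes M)_x\to P$ has codimension at most $3\rho\rk B$ in $P(x)$. Since $F'$ is connective, some map from a free module to $F'_x$ is surjective on $H^0(F'(x))$. So \eqref{minor} gives
\[
f_x(F')\ge f_x(F)\rk M-3\rho\rk B.
\]
Thus $\df F'\le\delta\rk M+6\rho\rk B$, whereas $\rk F'\ge\rho(\rk M-\rk B)>0$. Consequently,
\[
\frac{\df F'}{\rk F'}\le\Big(\frac1{cq+1}+\frac{12c}q\Big)\Big(1-\frac{2c}q\Big)^{-1}.
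\]
The constant $c$ does not depend on $q$, so the right side tends to $0$ as $q\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{key-pf}
Let $X$ be a quasi-compact, separated algebraic space with the resolution property, and let $\alpha\in H^2(X,\bG_m)$ be killed by $n>0$. Choose a torsor $W\to X$ as in Lemma \ref{jou}, and replace it by $W\times\bA^1$ to make its relative dimension positive. By \cite[Thms.~C and D]{Ryd15}, $X$ is a cofiltered limit, along affine maps, of separated algebraic spaces $X_\lambda$ of finite type over $\bZ$. For large $\lambda$, the torsor descends to one over $X_\lambda$ with affine total space, and $\alpha$ descends to a class killed by $n$. Azumaya algebras pull back, so we may replace $X$ by a connected component of $X_\lambda$. This places us in the setting of \S\ref{setting}.

By Propositions \ref{start} and \ref{step}, the statement $(\mathrm H_0)$ holds. In particular, there is a twisted vector bundle of positive rank on $X$, so $\alpha\in\Br(X)$.\qed

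\section{Global conclusions}

It remains to combine Theorem \ref{key} with cohomological purity, which we first carry over to algebraic spaces.

\subsection{Proof of Theorem \ref{purity}}\label{purity-pf}
Let $\iota\colon X-Z\hookrightarrow X$ be the inclusion, let $S$ be the spectrum of a strict local ring of $X$, and let $S^\circ\subset S$ be the preimage of $X-Z$. The local rings of $S$ at the points of $S-S^\circ$ are regular of dimension $\ge2$ or complete intersections of dimension $\ge4$. Such rings are parafactorial, so, by \cite[XI, \S3, especially 3.13]{SGA2}, we have $\bG_m(S)=\bG_m(S^\circ)$ and $\Pic(S^\circ)=0$. By \cite[Thm.~1.1]{Ces19} and \cite[Thm.~1.1.4]{CS24}, we also have $H^2(S^\circ,\bG_m)_\tors=H^2(S,\bG_m)_\tors=0$. In other words, $\iota_*\bG_m=\bG_m$ and $R^1\iota_*\bG_m=0$, and $R^2\iota_*\bG_m$ is torsion free. The Leray spectral sequence gives the exact sequence
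\[
0\to H^2(X,\bG_m)\to H^2(X-Z,\bG_m)\to H^0(X,R^2\iota_*\bG_m),
\]
so $H^2(X,\bG_m)_\tors\isomto H^2(X-Z,\bG_m)_\tors$. By Theorem \ref{key}, the composite
\[
\Br(X)\to\Br(X-Z)\hookrightarrow H^2(X-Z,\bG_m)_\tors
\]
is then bijective, and hence so are both of its factors.\qed

\subsection{Proof of Theorem \ref{AG}}\label{AG-pf}
By \cite[0ADD]{SP}, the largest open subscheme $X^\circ\subset X$ contains the points of height $\le1$; in particular, the rings $\cO_{X,x}$ in the statement make sense. By \cite[Thm.~1.2]{Ces19},
\[
\textstyle H^2(X^\circ,\bG_m)=\bigcap_{x\text{ of height }1}H^2(\cO_{X,x},\bG_m)\qquad\text{in}\qquad H^2(K,\bG_m)=\Br(K).
\]
All of these groups are therefore torsion, and $H^2(\cO_{X,x},\bG_m)=\Br(\cO_{X,x})$ by the affine case. Theorem \ref{purity}, applied to $Z=X-X^\circ$, identifies the left side with $\Br(X)$.\qed

\appendix

\section{A failure of purity for Azumaya algebras}\label{app}

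We prove Theorem \ref{counter}. The idea is to attach a singular, nonseparated piece far from $Z$ that forces vector bundles to come from a projective plane, in such a way that extending across $Z$ forces them to split.

We work over $\bC$. Let $\Sigma$ and $\Pi$ be two copies of $\bP^2$, and set $H:=\Sigma\times\Pi$. Let $X_0$ be the $\bP^3$-bundle over $\Sigma$ that compactifies the total space of $\cO_\Sigma(-1)^{\oplus3}$, and let $Z\subset X_0$ be the zero section. The divisor at infinity is $H$, and $X_0-Z$ is the total space of $\cO_H(1,1)$, with $H$ as its zero section. Let $r\colon X_0-Z\to H\to\Pi$ be the projection.

\begin{lemma}\label{split}
If the restriction to $H$ of a vector bundle $E$ on $X_0$ is the pullback of a vector bundle $E_0$ on $\Pi$, then $E_0$ is a direct sum of line bundles.
\end{lemma}

\begin{proof}
The variety $X_0-Z$ is the complement of the vertex in the projective cone $P$ over the Segre embedding of $H$. This cone is normal, and $H$ is a hyperplane section of it. Let $\cH$ be the reflexive extension of $\mathcal{H}om(r^*E_0,E|_{X_0-Z})$ to $P$. By the Enriques--Severi--Zariski lemma, $H^1(P,\cH(-m))=0$ for large $m$. For $m\ge1$, the K\"unneth formula gives
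\[
H^1(H,\cH(-m)|_H)=H^1(\Sigma\times\Pi,\cO_\Sigma(-m)\boxtimes\mathcal{E}nd(E_0)(-m))=0.
\]
By descending induction, $H^1(P,\cH(-1))=0$. So the given isomorphism over $H$ lifts to a map $r^*E_0\to E|_{X_0-Z}$. This map is an isomorphism, since otherwise its determinant would vanish on a divisor of $P$ that misses $H$.

Now restrict to a fiber $\bA^3$ of $X_0-H\to\Sigma$. The pullback of $E_0$ to $\bA^3-\{0\}$ extends to a vector bundle on $\bA^3$, so its $H^1$ vanishes. This group is $\bigoplus_{m\in\bZ}H^1(\Pi,E_0(m))$, so $E_0$ splits by the criterion of Horrocks \cite{Hor64}.
\end{proof}

Let $N$ be the total space of $\cO_\Sigma(-1)^{\oplus2}$. The map $b\colon N\to N':=\Spec\Gamma(N,\cO_N)$ contracts the zero section $\Sigma$ to a point and is an isomorphism elsewhere. Let $Y$ be the scheme obtained by gluing $N$ and $N'$ along $N-\Sigma$. It contains $\Sigma$ as a closed subscheme.

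\begin{lemma}\label{rigid}
The restriction to $H=\Sigma\times\Pi$ of any vector bundle $E$ on $Y\times\Pi$ is a pullback from $\Pi$.
\end{lemma}

\begin{proof}
The bundles $E|_{N\times\Pi}$ and $(b\times\mathrm{id})^*(E|_{N'\times\Pi})$ on the smooth variety $N\times\Pi$ agree away from $H$, which has codimension $2$. So they are isomorphic, and $b$ maps $\Sigma$ to a point.
\end{proof}

\subsection{Proof of Theorem \ref{counter}}
Let $\widetilde X$ be the union of $X_0$ and $Y\times\Pi$ along their common closed subscheme $H$. Choose a smooth cubic $C\subset\Pi$ and distinct points $\sigma_1,\sigma_2\in\Sigma(\bC)$, and set $C_i:=\{\sigma_i\}\times C\subset H$. Let $\nu\colon\widetilde X\to X$ be the pinching that identifies $C_1$ with $C_2$. It exists as a scheme of finite type over $\bC$ by \cite[\S5]{Fer03}: the union of $X_0-Z$ and $N\times\Pi$ is an open neighborhood of $H$ that is affine over $H$, so every finite subset of $H$ lies in an affine open of $\widetilde X$. The closed subset $Z\subset X$ has codimension $3$ and lies in the smooth open $X_0-H$.

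Let $\iota\colon C\hookrightarrow X$ be the common image of the $C_i$. Dividing the restriction of a unit to $C_1$ by its restriction to $C_2$ gives an exact sequence of \'etale sheaves
\[
1\to\bG_m\to\nu_*\bG_m\to\iota_*\bG_m\to1.
\]
Let $\alpha\in H^2(X,\bG_m)$ be the boundary of a line bundle $L\in\Pic(C)$ of order $2$. By Milnor patching \cite[\S2]{Fer03}, an $\alpha$-twisted vector bundle on $X$ amounts to a vector bundle $E$ on $\widetilde X$ with an isomorphism
\begin{equation}\label{twist}
E|_{C_1}\simeq E|_{C_2}\otimes L,
\end{equation}
and likewise over $X-Z$.

\emph{The class $\alpha|_{X-Z}$ is that of an Azumaya algebra of degree $2$.} The map $r$ and the projection of $Y\times\Pi$ glue to a map $\widetilde X-Z\to\Pi$. Let $E$ be the pullback of $E_0:=\Coker(\cO_\Pi(-1)\to\cO_\Pi^{\oplus3})$. The bundle $E_0|_C$ has rank $2$ and degree $3$. A line bundle quotient of it is globally generated, and is nontrivial because $C$ does not lie on a line, so it has degree $\ge2$. Thus $E_0|_C$ is stable. By Atiyah's classification \cite{Ati57}, a stable bundle of rank $2$ and odd degree on $C$ is determined by its determinant. Hence $E_0|_C\simeq E_0|_C\otimes L$, which gives \eqref{twist}.

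\emph{The class $\alpha$ does not lie in $\Br(X)$.} Otherwise some vector bundle $E$ of positive rank on $\widetilde X$ satisfies \eqref{twist}. By Lemmas \ref{rigid} and \ref{split}, $E|_H$ is the pullback of a bundle $\bigoplus_i\cO_\Pi(m_i)$, so
\[
\textstyle\bigoplus_i\cO_C(m_i)\simeq\bigoplus_i\cO_C(m_i)\otimes L.
\]
The Krull--Schmidt theorem and a comparison of degrees show that $L$ is trivial, a contradiction.

By \cite[Thm.~1.1]{Ces19}, $\alpha$ is the only class in $H^2(X,\bG_m)$ that restricts to $\alpha|_{X-Z}$. So $\alpha|_{X-Z}$ is not in the image of $\Br(X)$.\qed

\end{document}
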